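\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb,mathtools,enumitem,hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{remark}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\MM}{\mathfrak{M}}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\KS}{KS}
\DeclareMathOperator{\Def}{Def}

\title[Uniruled divisors and intermediate Jacobians]{Uniruled divisors and intermediate Jacobians of hyper-K\"ahler varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
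We consider a deformation class of hyper-K\"ahler manifolds with $b_2\geq 5$ in which one projective member contains a uniruled divisor. We prove that the Abel--Jacobi map for one-cycles is surjective on every projective member, as predicted by the generalized Hodge conjecture. The main step is to construct an ample divisor with uniruled components on each of them. We also prove the Kuga--Satake--Hodge conjecture for every hyper-K\"ahler variety with $b_3\neq0$ which contains a prime exceptional divisor. The arguments do not use any model of the deformation class.
\end{abstract}

\maketitle

\section{Introduction}

Grothendieck's generalized Hodge conjecture predicts that every Hodge structure of level one in the cohomology of a projective manifold is explained by a family of algebraic cycles. Hyper-K\"ahler varieties provide natural examples of such Hodge structures, because they have no holomorphic forms of odd degree.

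Let $X$ be a hyper-K\"ahler variety of dimension $2n\geq4$. Since $H^{3,0}(X)=0$, the intermediate Jacobians $J^3(X)$ and $J^{4n-3}(X)$ are dual abelian varieties. In these two degrees the conjecture says that the Abel--Jacobi maps
\[
\Phi^2\colon \CH^2(X)_{\mathrm{alg}}\to J^3(X),\qquad
\Phi_1\colon \CH_1(X)_{\mathrm{alg}}\to J^{4n-3}(X)
\]
are surjective. The question is tied to the second cohomology. O'Grady \cite{OG21}, for varieties of generalized Kummer type, and Voisin \cite{Voi22}, in general, found that $J^3(X)$ is made of factors of the Kuga--Satake variety $\KS(X)$. The Kuga--Satake--Hodge conjecture asks for an algebraic cycle relating $H^2(X)$ to $\KS(X)$; see Conjecture \ref{conj:KS}.

For one series of deformation classes, both problems are solved \cite{Mar23,Voi22}.

\begin{theorem}[Markman, Voisin]\label{thm:known}
If $X$ is of generalized Kummer type, then $\Phi^2$ and $\Phi_1$ are surjective, and the Kuga--Satake--Hodge conjecture holds for $X$.
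\end{theorem}

This result underlies the recent proofs of the Hodge conjecture for these varieties \cite{FF26,WW26}. Its proof starts from the universal sheaf on a moduli space of sheaves on an abelian surface, and so it says nothing about other deformation classes.

In this paper we look for cycles without knowing any model of $X$. We use instead the following condition.
\begin{enumerate}
\item[(U)] Some projective hyper-K\"ahler manifold deformation equivalent to $X$ contains a uniruled prime divisor.
\end{enumerate}
It holds for all known deformation classes, and a conjecture of Voisin \cite{Voi16} predicts that it always does.

\begin{theorem}\label{thm:AJ}
Let $X$ be a hyper-K\"ahler variety with $b_2(X)\geq5$ which satisfies \textup{(U)}. Then $\Phi_1$ is surjective. Equivalently, the generalized Hodge conjecture holds for $H^{4n-3}(X,\QQ)$.
\end{theorem}

A prime divisor is called \emph{exceptional} if its Beauville--Bogomolov square is negative. When $X$ itself contains such a divisor, we also obtain cycles of codimension two.

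\begin{theorem}\label{thm:KS}
Let $X$ be a hyper-K\"ahler variety with $b_3(X)\neq0$ which contains a prime exceptional divisor. Then:
\begin{enumerate}[label=(\roman*)]
\item the Kuga--Satake--Hodge conjecture holds for $X$;
\item if $b_2(X)\geq5$ and $\NS(X)$ is not an isotropic lattice of rank $2$, then $\Phi^2$ is surjective.
\end{enumerate}
\end{theorem}

These results fall short of extending all of Theorem \ref{thm:known}. In Picard rank one we do not prove the surjectivity of $\Phi^2$ or the Kuga--Satake--Hodge conjecture. We only reduce them to the Lefschetz standard conjecture in degree $3$ for $X$ (Corollary \ref{cor:standard}). Moreover, the only known examples with $b_3\neq0$ are of generalized Kummer type, so what is new in Theorems \ref{thm:AJ} and \ref{thm:KS} is that they do not depend on a classification.

\subsection*{Ingredients of the proof}
On a uniruled divisor, the symplectic form is pulled back from the base of the ruling. If the divisor is ample, the Hodge--Riemann relations show that no nonzero class in $H^3(X,\QQ)$ can have the same property. The ruling therefore detects all of $H^3(X,\QQ)$. This is in the spirit of the classical treatment of uniruled varieties \cite{CM78}, and it reduces Theorem \ref{thm:AJ} to the following statement, which has no hypothesis on $b_3$.

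\begin{theorem}\label{thm:uniruled}
Let $X$ be a hyper-K\"ahler variety with $b_2(X)\geq5$ which satisfies \textup{(U)}. Then every ample class on $X$ has a positive multiple which is represented by an effective divisor with uniruled components.
\end{theorem}

Such divisors were constructed by Charles, Mongardi and Pacienza \cite{CMP24} for $\mathrm{K}3^{[n]}$-type and by Mongardi and Pacienza \cite{MP18} for generalized Kummer type, outside finitely many components of the moduli spaces in each dimension. Bertini \cite{Ber} and Bertini and Grossi \cite{BG} treated certain components for O'Grady's types. Theorem \ref{thm:uniruled} applies to all components. It does not control the class of the rational curves, which cannot always be primitive \cite{OSY19}.

As in the argument of Bogomolov and Mumford for K3 surfaces \cite{MM83}, we glue two rational curves and deform their union. We use Ran's dimension estimate \cite{Ran95} in the same way as \cite{CMP24}. The additional observation is that, if Theorem \ref{thm:uniruled} holds for a polarization $\beta$, then it holds for every polarization $h$ orthogonal to $\beta$ in the abstract lattice. Indeed, a monodromy translate of $\beta$ and its mirror image in the line $\QQ h$ add up to a multiple of $h$. As the lattice has three positive directions, two such steps lead from any polarization to any other.

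Theorem \ref{thm:KS} is proved in the last section. It uses the monodromy involution that Markman attaches to a divisorial contraction.

\section{Preliminaries on the third cohomology and on moduli}

A hyper-K\"ahler variety is a projective irreducible holomorphic symplectic manifold, of dimension $2n\geq 4$. Cohomology has rational coefficients unless stated otherwise. We write $q(x,y)$ for the Beauville--Bogomolov form, set $q(x)=q(x,x)$, and use $q$ to identify $H_2(X)$ with $H^2(X)$. We denote by $\sigma$ a symplectic form and put
\[
t=\sigma+\bar\sigma\in H^2(X,\mathbb{R}).
\]
Thus $q(t)>0$, and $t$ is orthogonal to $H^{1,1}(X)$.

By \cite{Ver96,LL97}, the Lie algebra $\mathfrak{so}(H^2(X),q)$ acts on $H^\bullet(X)$ by derivations of degree zero, extending its action on $H^2(X)$. The operator which acts by $i(p-p')$ on $H^{p,p'}(X)$ is given by the infinitesimal rotation of the plane $\langle\operatorname{Re}\sigma,\operatorname{Im}\sigma\rangle$. The next two lemmas are essentially in \cite{OG21,Voi22}.

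\begin{lemma}\label{lem:B}
There are alternating forms $B_v$ on $H^3(X,\CC)$, depending linearly on $v\in H^2(X,\CC)$ and compatible with monodromy operators, such that
\[
\int_X\alpha\,\alpha'\,v^{2n-3}=q(v)^{n-2}B_v(\alpha,\alpha').
\]
They have the following properties.
\begin{enumerate}[label=(\roman*)]
\item If $q(u,v)=0$, then $(2n-3)\int_X\alpha\,\alpha'\,u\,v^{2n-4}=q(v)^{n-2}B_u(\alpha,\alpha')$.
\item If $h$ is ample, no nonzero Hodge substructure of $H^3(X)$ is isotropic for $B_h$.
\item If $q(v)\neq0$, then $B_v$ is nondegenerate.
\end{enumerate}
\end{lemma}

\begin{proof}
As $H^3(X,\CC)=F^1H^3(X,\CC)$, we have $\alpha\alpha'\sigma^k=0$ for $k\geq n$. Hence the polynomial $v\mapsto\int\alpha\alpha'v^{2n-3}$ vanishes to order at least $n-2$ at $\sigma$. By the local Torelli theorem, the same holds on an open subset of the irreducible quadric $q=0$. The polynomial is therefore $q^{n-2}$ times a linear form. Differentiating gives (i). Since $H^1(X)=0$, all of $H^3(X)$ is primitive, and (ii) follows from the Hodge--Riemann relations. For (iii), note that $\mathrm{Spin}(H^2(X,\CC))$ acts on $H^\bullet(X,\CC)$ by ring automorphisms, and moves $v$ to a nonzero multiple of $h$.
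\end{proof}

Let $T=\NS(X)^\perp\subset H^2(X)$, an irreducible Hodge structure. The Kuga--Satake variety $\KS(X)$ is defined up to isogeny by $H^1(\KS(X))=C^+(T)$. The Hodge structure on this even Clifford algebra is obtained from left multiplication by the spin group.

\begin{lemma}\label{lem:spin}
The Hodge structure $H^3(X)(1)$ embeds in a direct sum of copies of $H^1(\KS(X))$.
\end{lemma}

\begin{proof}
Only the types $(2,1)$ and $(1,2)$ occur in $H^3(X)$. In standard coordinates, every weight of $\mathfrak{so}(H^2(X,\CC))$ on $H^3(X,\CC)$ thus has first coordinate $\pm\frac12$. By invariance under the Weyl group, all coordinates are $\pm\frac12$. The irreducible constituents are therefore spin or half-spin representations, and $H^3(X)$ embeds equivariantly in a sum of copies of the Clifford algebra of $H^2(X)$. As a left $C^+(T)$-module, that algebra is free. The rotation which defines the Hodge structures lies in $\mathfrak{so}(T_{\mathbb R})$, and the claim follows.
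\end{proof}

We use the formulation of \cite[Conjecture 2.4 and Remark 2.5]{FF25}.

\begin{conjecture}[Kuga--Satake--Hodge conjecture]\label{conj:KS}
Some algebraic cycle on $X\times\KS(X)^2$ induces an injective morphism $T\to H^2(\KS(X)^2)$.
\end{conjecture}

Let $N^1H^3(X)$ be the space of classes which vanish on a nonempty Zariski open subset of $X$. It is the sum of the images of the Gysin maps $H^1(\widetilde D)(-1)\to H^3(X)$, where $\widetilde D$ runs through resolutions of prime divisors. The map $\Phi^2$ is surjective if and only if $N^1H^3(X)=H^3(X)$. The following criterion is a variant of Voisin's argument in \cite{Voi22}.

\begin{proposition}\label{prop:criterion}
Suppose that $B_t$ is nonzero on $N_\CC$ for some Hodge substructure $N\subset N^1H^3(X)$. Then Conjecture \ref{conj:KS} holds for $X$.
\end{proposition}

\begin{proof}
Choose an abelian variety $A$ with $H^1(A)\cong N^\vee(-2)$. The inclusion of $N$ defines a Hodge class $z\in H^3(X)\otimes H^1(A)$. By semisimplicity, $z$ is a sum of push-forwards of Hodge classes in spaces $H^1(\widetilde D)\otimes H^1(A)$. It is therefore algebraic, by the Lefschetz $(1,1)$ theorem.

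Let $z_1,z_2$ be its two pull-backs to $X\times A\times A$, and let $h$ be ample. By Lemma \ref{lem:B}(i), the algebraic class $z_1z_2h^{2n-4}$ induces a nonzero multiple of the map
\[
T\to H^1(A)\otimes H^1(A),\qquad u\mapsto B_u|_N.
\]
This map is nonzero on $t\in T_{\mathbb R}$, hence injective. By Lemma \ref{lem:spin}, $A$ is an isogeny factor of a power of $\KS(X)$. We can thus choose two homomorphisms $\KS(X)\to A$ such that the composite $T\to H^1(\KS(X))^{\otimes2}$ is still nonzero, and hence injective.
\end{proof}

We now collect what we need about moduli. Assume that $b_2\geq5$. Let $\MM$ be a connected component of the moduli space of marked manifolds, with lattice $\Lambda$ of signature $(3,b_2-3)$. Let $\Gamma\subset O(\Lambda)$ be the monodromy group, that is, the stabilizer of $\MM$. We omit markings from the notation, and call $h\in\Lambda_\QQ$ \emph{positive} if $q(h)>0$. For such $h$, let $\MM_h\subset\MM$ be the locus where $h$ is ample.

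\begin{theorem}\label{thm:moduli}
The following statements hold.
\begin{enumerate}[label=(\roman*)]
\item The period map of $\MM$ is surjective, a member of $\MM$ is projective if and only if it has a positive rational $(1,1)$-class, and $\Gamma$ has finite index in $O(\Lambda)$ \cite{Huy99,Ver13,BL22}.
\item There is a set $\Delta\subset\Lambda$ of negative vectors, with only finitely many squares, with the following property. The K\"ahler cone of any $X\in\MM$ is a connected component of the complement, in the positive cone, of the hyperplanes $\delta^\perp$ with $\delta\in\Delta\cap\NS(X)$ \cite{AV15,AV20}.
\item The period map identifies $\MM_h$ with the complement of a locally finite union of hyperplanes in one of the two components of the domain of periods orthogonal to $h$. In particular, $\MM_h$ is connected \cite[\S7]{Mar11}, \cite{AV20}.
\item Let $X,X'\in\MM$ be projective. A parallel transport Hodge isometry between them is the composite of an isometry induced by a birational map and of reflections in prime exceptional divisors. These reflections are monodromy operators \cite[Theorem 1.6 and \S6]{Mar11}.
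\end{enumerate}
\end{theorem}

If $X\in\MM$, then the complex conjugate manifold $\overline X$, with the same marking, is also in $\MM$, since it lies on a twistor line through $X$. Conjugation changes the sign of the classes of divisors and of curves. In particular, it exchanges $\MM_h$ and $\MM_{-h}$.

\begin{lemma}\label{lem:span}
Assume that the hyper-K\"ahler variety $X$ has $b_2\geq5$ and contains a prime exceptional divisor, and that $\NS(X)$ is not isotropic of rank $2$. Then the prime exceptional divisors span $\NS(X)_\QQ$.
\end{lemma}

\begin{proof}
The isometries of $\NS(X)$ which, extended by the identity on $T$, belong to $\Gamma$ form a subgroup of finite index in $O(\NS(X))$. By Theorem \ref{thm:moduli}(iv), this subgroup preserves the span in question. It acts irreducibly on $\NS(X)_\QQ$. In rank at least $3$ this is Borel's density theorem. In the anisotropic case of rank $2$, the subgroup contains an element of infinite order, whose eigenlines are the two irrational isotropic lines.
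\end{proof}

\section{Uniruled divisors and their deformations}

\begin{definition}
A \emph{ruling} of a prime divisor $D\subset X$ is an irreducible projective family of curves, of dimension $2n-2$, which covers $D$ and whose general member is an integral rational curve. The \emph{class} of the ruling is the class $\ell\in H^2(X)$ of these curves.
\end{definition}

Every uniruled prime divisor has a ruling. Given one, after a generically finite base change we obtain a smooth projective variety $Y$ of dimension $2n-2$ and a dominant rational map $Y\times\PP^1\dashrightarrow D$ which parametrizes the general curve birationally. Resolving this map by blow-ups with smooth centres gives morphisms
\[
Y\xleftarrow{\ p\ }\widetilde D\xrightarrow{\ j\ }X.
\]
All holomorphic $2$-forms on $\widetilde D$ come from $Y$. Hence $j^*t=p^*t_Y$ for a class $t_Y\in H^2(Y,\mathbb R)$.

\begin{lemma}\label{lem:class}
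The class $\ell$ is a positive rational multiple of $[D]$.
\end{lemma}

\begin{proof}
Let $x\in H^{1,1}(X)$. By the Fujiki relation, $\int_X x\,[D]\,t^{2n-2}=c\,q(x,D)$ for a constant $c>0$. Computed on $\widetilde D$, the same integral is a constant times $q(x,\ell)\int_Yt_Y^{2n-2}$. So $\ell$ and $[D]$ are proportional. Both pair positively with an ample class.
\end{proof}

\begin{proposition}\label{prop:AJ}
If $X$ contains an ample effective divisor with uniruled components, then $\Phi_1$ is surjective.
\end{proposition}

\begin{proof}
Let first $D$ be any uniruled prime divisor. The K\"unneth and blow-up formulas give
\[
H^3(\widetilde D)=p^*H^3(Y)\oplus H^1(Z)(-1),
\]
where $Z$ is the disjoint union of $Y$ and of the centres of the blow-ups. The projection onto the second summand is induced by an algebraic cycle. Composing it with $j^*$, we obtain an algebraic correspondence
\[
a_D\colon H^3(X)\to H^1(Z)(-1).
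\]
If $\alpha,\alpha'\in\ker a_D$, then $j^*(\alpha\alpha't^{2n-4})$ is the pull-back of a class of degree $4n-2$ on $Y$. This class vanishes, because $\dim Y=2n-2$. By Lemma \ref{lem:B}(i), $\ker a_D$ is isotropic for $B_{[D]}$.

Now let $h=\sum m_i[D_i]$ be ample, with all $D_i$ uniruled. The Hodge structure $\bigcap_i\ker a_{D_i}$ is isotropic for $B_h$, so it is zero by Lemma \ref{lem:B}(ii). Restricting to complete intersection curves in the various $Z$, we obtain a smooth projective curve $C$, possibly disconnected, and an algebraic injection $H^3(X)\to H^1(C)(-1)$. Its transpose is a family of one-cycles parametrized by $C$ which induces a surjection from $H^1(C)$ onto $H^{4n-3}(X)$. The resulting surjection $J(C)\to J^{4n-3}(X)$ factors through $\Phi_1$.
\end{proof}

For a nonzero class $\beta\in\NS(X)_\QQ$, let $\Def(X,\beta)\subset\Def(X)$ be the smooth hypersurface germ along which $\beta$ remains of type $(1,1)$. The first case of the next proposition is due to \cite{CMP24}.

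\begin{proposition}\label{prop:glue}
Let $D_1\subset X$ be a prime divisor with a ruling of class $\ell_1$. Let $\beta$ be one of the following classes:
\begin{enumerate}[label=(\roman*)]
\item $\beta=\ell_1$;
\item $\beta=\ell_1+\ell_2$, where $\ell_2$ is the class of a ruling of a prime divisor $D_2\neq D_1$ with $q(D_1,D_2)>0$.
\end{enumerate}
Then every projective deformation $X_s$, with $s\in\Def(X,\beta)$ close to $0$, contains a uniruled prime divisor. In case \textup{(i)}, its class can be taken in $\QQ\beta$.
\end{proposition}

\begin{proof}
We treat (ii) first. For $x\in X$, let $O_x$ be the set of points rationally equivalent to $x$; it is a countable union of subvarieties. By \cite[Theorem 1.3]{Voi16}, the points $x$ with $\dim O_x\geq2$ lie in a countable union of subvarieties of codimension at least $2$. Hence $\dim O_x\leq1$ for very general $x\in D_1$.

Let $W\subset D_2$ be the union of the non-integral members of the second ruling. Then $\dim W\leq 2n-2$, and $W$ is covered by rational curves. Each of its points is therefore rationally equivalent to a point of a general hyperplane section $W'$ of $W$, which has dimension at most $2n-3$. If a very general point of $D_1$ were equivalent to a point of $W'$, Mumford's theorem \cite{Mum68} would force $\sigma^{n-1}$ to vanish on the smooth locus of $D_1$. This is impossible, because $\sigma$ has rank $2n-2$ on any hyperplane of a tangent space. Thus $O_x\cap W=\emptyset$ for very general $x\in D_1$.

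Fix a very general $x\in D_1\setminus D_2$, and an integral member $C_1$ of the first ruling through $x$. By Lemma \ref{lem:class}, $C_1$ meets $D_2$ at some point $y$. Since $y\in O_x$, it lies on an integral member $C_2$ of the second ruling. Glue the normalizations of $C_1$ and $C_2$ at points over $y$, and mark a point over $x$. We obtain a one-pointed stable map $\varphi$ of genus zero and class $\beta$.

We claim that $\varphi$ is isolated among the stable maps of this kind which send the marked point to $x$. The image of any such map lies in $O_x$, which contains only countably many irreducible curves. The image cycle is therefore locally constant, and equals $C_1+C_2$ near $\varphi$. A stable map with this reduced image cycle has exactly two non-contracted components. By stability, a contracted tree would have to join them and carry the marked point, which is excluded as $x\notin C_2$. There remain finitely many choices for the node and for the marked point. This proves the claim.

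Let $\mathcal X\to\Def(X)$ be the Kuranishi family and set $H=\Def(X,\beta)$. Let $\mathcal M$ be an irreducible component of the germ at $\varphi$ of the space of one-pointed genus zero stable maps to the fibres of $\mathcal X$. As $K_X=0$, the expected relative dimension is $2n-2$. Deformation theory then gives
\[
\dim\mathcal M\geq 2n-2+\dim\Def(X)=2n-1+\dim H;
\]
see \cite{Ran95} and \cite[\S3]{CMP24}. On the other hand, $\mathcal M$ lies over $H$, since the class of a curve is a Hodge class.

By the claim, the evaluation map $\mathcal M\to\mathcal X|_H$ is a finite map of germs. Its image $\mathcal D$ is an irreducible analytic germ of the same dimension as $\mathcal M$. Since $X$ is not uniruled, the central fibre of $\mathcal D\to H$ has dimension at most $2n-1$. It follows that $\dim\mathcal D=2n-1+\dim H$, and that $\mathcal D\to H$ is open with fibres of dimension $2n-1$. Each nearby $X_s$ thus contains a piece of hypersurface all of whose points lie on rational curves. If $X_s$ is projective, its rational curves form countably many algebraic families. One of them then sweeps out a divisor.

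In case (i), we apply the same argument to the normalization of $C_1$ alone. The nearby stable maps have irreducible domain, so their images have class proportional to $\beta$. The last assertion follows from Lemma \ref{lem:class}.
\end{proof}

\begin{remark}\label{rmk:spread}
The varieties in $\MM_h$ are the fibres of a smooth projective family over a smooth irreducible variety $S_h$, an open subset of a Hilbert scheme, which is locally submersive over the spaces $\Def(X,h)$. For fixed $\ell$, the fibres which carry a ruling of class $\ell$ form a constructible set, by the theory of Chow varieties. If $\ell$ is not proportional to $h$, this is to be read locally on the base. Consequently, let $M\subset\MM_h$ be a connected submanifold, and suppose that all members of some open subset of $M$ carry a ruling. As there are countably many classes, one of the classes that occur is the class of a ruling on a very general member of $M$.
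\end{remark}

\section{Proof of Theorem \ref{thm:AJ} and Theorem \ref{thm:uniruled}}

Fix a deformation class with $b_2\geq5$, and let $\MM$, $\Lambda$ and $\Gamma$ be as above. We say that a positive class $h\in\Lambda_\QQ$ is \emph{good} if a very general member of $\MM_h$ contains a uniruled prime divisor. This depends only on the $\Gamma$-orbit of the line $\QQ h$.

Note that a positive class $\beta$ to which Proposition \ref{prop:glue} applies is good. Indeed, all members of $\Def(X,\beta)$ are then projective, and one of $\pm\beta$ is ample on those of Picard rank one, hence on an open set. We conclude by Remark \ref{rmk:spread}.

We shall use Eichler transvections. For an isotropic vector $e\in\Lambda$ and $a\in e^\perp$, set
\[
\tau_a(x)=x+q(x,e)\,a-q(x,a)\,e-\tfrac12\,q(a)\,q(x,e)\,e.
\]
The map $a\mapsto\tau_a$ is a homomorphism to $O(\Lambda_\QQ)$. A subgroup of finite index in $O(\Lambda)$ contains $\tau_a$ whenever $a\in e^\perp\cap M\Lambda$, for a suitable integer $M>0$. Since $b_2\geq5$, rational isotropic lines exist by Meyer's theorem, and they are then dense among the real ones.

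\begin{lemma}\label{lem:uniform}
Let $\beta$ be good. There are $k\in\QQ_{>0}$ and a finite set $\mathcal B$ of isometry classes of rational quadratic planes with the following property. Let $\beta'\in\pm\Gamma\beta$, and let $X\in\MM_{\beta'}$ have Picard rank $2$, with $\NS(X)_\QQ\notin\mathcal B$. Then a very general small deformation of $X$ which preserves $\NS(X)$ carries a ruling of class $k\beta'$.
\end{lemma}

\begin{proof}
A very general member of $\MM_\beta$ has Picard rank one. By Remark \ref{rmk:spread}, for some $k$ all fibres over a dense Zariski open subset $U\subset S_\beta$ carry a ruling of class $k\beta$. Let $\mathcal B$ consist of the rational N\'eron--Severi spaces of rank $2$ which occur at very general points of the finitely many divisorial components of $S_\beta\setminus U$. The deformations of $X$ which preserve $\NS(X)$ define a hypersurface germ in $S_\beta$. If this germ missed $U$, it would be open in one of those components, and $\NS(X)_\QQ$ would be in $\mathcal B$. This proves the lemma for $\beta'=\beta$. The other cases follow by changing the marking and by complex conjugation.
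\end{proof}

\begin{lemma}\label{lem:arithmetic}
Let $\beta,h\in\Lambda$ be positive. Let $\Gamma'\subset O(\Lambda)$ have finite index, and let $\mathcal B$ be a finite set of isometry classes of rational quadratic planes. There exists $\gamma\in\Gamma'$ such that $P=\QQ h+\QQ\gamma\beta$ has signature $(1,1)$, is not in $\mathcal B$, and contains no element of $\Delta$.
\end{lemma}

\begin{proof}
Put $c=q(h)q(\beta)$. Choose an isotropic $e\in\Lambda$ with $q(e,\beta)q(e,h)\neq0$. Choose a sublattice $L\subset e^\perp$ such that $e^\perp\otimes\QQ=\QQ e\oplus L_\QQ$. It is nondegenerate of rank $b_2-2\geq3$. The function $f(a)=q(\tau_a\beta,h)$ is a polynomial of degree two on $L$, whose quadratic part is a nonzero multiple of $q(a)$. Let $M$ be such that $\tau_a\in\Gamma'$ for $a\in ML$.

Let $N$ be larger than $q(h)$, $q(\beta)$ and all $-q(\delta)$ with $\delta\in\Delta$. Take a large prime $p\equiv-1\pmod{8\,N!}$. By quadratic reciprocity, the positive integers up to $N$ are squares modulo $p$, while $-1$ is not. In particular $c=u^2$ with $u\in\ZZ_p^\times$.

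After completing the square, $f$ is the sum of a constant and a unimodular quadratic form over $\ZZ_p$ in at least three variables. Such a form takes every value in $\ZZ_p$. Choose $a_0\in L\otimes\ZZ_p$ with $f(a_0)=u+p$. Then choose $a\in ML$ with $a\equiv a_0\pmod{p^2}$ and $f(a)^2>c$, and set $\gamma=\tau_a$. The integer $c-f(a)^2$ is negative and has $p$-adic valuation one, and
\[
P\cong\bigl\langle q(h)\bigr\rangle\oplus\Bigl\langle\frac{c-f(a)^2}{q(h)}\Bigr\rangle .
\]
Thus $P$ has signature $(1,1)$. Its discriminant has odd valuation at $p$, so $P\notin\mathcal B$ if $p$ is large. Finally, a $p$-adic unit represented by $P$ is congruent modulo $p$ to $q(h)$ times a square, and so it is a square modulo $p$. None of the numbers $q(\delta)$ is.
\end{proof}

\begin{proposition}\label{prop:orthogonal}
Let $\beta$ and $h$ be positive classes with $q(\beta,h)=0$. If $\beta$ is good, then $h$ is good.
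\end{proposition}

\begin{proof}
We may assume that $\beta,h\in\Lambda$. Let $r\in O(\Lambda_\QQ)$ be the reflection in $h$; it fixes $\beta$. The group $\Gamma'=\Gamma\cap r\Gamma r$ has finite index in $O(\Lambda)$. Take $k$ and $\mathcal B$ from Lemma \ref{lem:uniform}, and then $\gamma\in\Gamma'$ and $P$ from Lemma \ref{lem:arithmetic}. Set
\[
\beta_1=\gamma\beta,\qquad \beta_2=-r\gamma\beta=-(r\gamma r)\beta .
\]
Both classes belong to $\pm\Gamma\beta$, and together they span $P$. With $f=q(\beta_1,h)$, we have
\[
\beta_1+\beta_2=\frac{2f}{q(h)}\,h,\qquad
q(\beta_1,\beta_2)=\frac{2f^2}{q(h)}-q(\beta)>0,
\]
where the inequality holds because $f^2>q(h)q(\beta)$.

By the surjectivity of the period map, there is $X\in\MM$ with $\NS(X)_\QQ=P$. As $P\cap\Delta=\emptyset$, the K\"ahler cone of $X$ is its whole positive cone. Replacing $X$ by $\overline X$ if necessary, we may assume that $\beta_1$ and $\beta_2$ are both ample. By Lemma \ref{lem:uniform}, after a very general deformation preserving $P$, the variety $X$ contains prime divisors $D_1$ and $D_2$ with rulings of classes $k\beta_1$ and $k\beta_2$. By Lemma \ref{lem:class}, these divisors are distinct and $q(D_1,D_2)>0$. Proposition \ref{prop:glue}(ii) applies to $k(\beta_1+\beta_2)$, which is a nonzero multiple of $h$. Hence $h$ is good.
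\end{proof}

It remains to find one good class.

\begin{proposition}\label{prop:start}
If \textup{(U)} holds, then some positive class is good.
\end{proposition}

\begin{proof}
Let $X_0\in\MM$ be projective, with a uniruled prime divisor of class $d$. If $q(d)>0$, then $d$ is good by Proposition \ref{prop:glue}(i). In any case, that proposition gives a neighbourhood $V$ of $0$ in $\Def(X_0,d)$ whose projective members contain a uniruled prime divisor with class in $\QQ d$.

Suppose that $q(d)<0$, and let $p$ be a large prime. By weak approximation, there is a positive rational class $x\in d^\perp$, close to the projection of an ample class of $X_0$, such that $q(x)$ has odd valuation at $p$. The hyperplane $x^\perp$ meets $V$. A very general point $X$ of the intersection is projective and contains a prime exceptional divisor. Its space $\NS(X)_\QQ=\QQ d+\QQ x$ has a discriminant of odd valuation at $p$, so it is anisotropic. By Lemma \ref{lem:span}, $X$ contains two prime exceptional divisors $E_1,E_2$ with independent classes.

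By \cite[Proposition 1.4]{Dru11} and \cite[\S3]{Mar13}, each $E_i$ has a ruling whose class $\ell_i$ satisfies $q(E_i,\ell_i)\in\{-1,-2\}$. Lemma \ref{lem:class} gives
\[
q(\ell_i)=q(E_i,\ell_i)^2/q(E_i)\in[-4,0).
\]
The positive rational number $q(\ell_1,\ell_2)^2-q(\ell_1)q(\ell_2)$ has odd valuation at $p$, and its denominator is bounded in terms of $\Lambda$. It therefore tends to infinity with $p$. Since distinct prime divisors pair non-negatively \cite[\S4]{Bou04}, we get $q(\ell_1,\ell_2)>4$ for large $p$. Then $\ell_1+\ell_2$ is positive, and it is good by Proposition \ref{prop:glue}(ii).

Suppose finally that $q(d)=0$. Prime exceptional divisors are uniruled, so by the previous case we may assume that no projective member of $\MM$ contains one. By Theorem \ref{thm:moduli}(iv), two projective members with the same period are then related by a birational map which respects the markings. Hence the existence of a uniruled prime divisor with class on a given line of $\Lambda_\QQ$ depends only on the period. It is also unchanged by complex conjugation.

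Choose an isotropic class $e_0\in H^{1,1}(X_0,\mathbb R)$ with $q(e_0,d)\neq0$. The hyperplane $e_0^\perp$ cuts $V$ transversally at $0$, so all nearby hyperplanes meet $V$. Take an isotropic $e\in\Lambda$ whose line is close to that of $e_0$, and $a\in e^\perp\cap\Lambda$ with $q(a)\neq0$. Let $\gamma=\tau_{ma}\in\Gamma$, with $m$ large and divisible. The lines spanned by $\gamma d$ and $\gamma^{-1}d$ are close to that of $e$, and $q(d,\gamma^{\pm1}d)\neq0$. Thus the planes
\[
P_\pm=\QQ d+\QQ\gamma^{\pm1}d
\]
have signature $(1,1)$, and the domains $\Omega_\pm$ of periods orthogonal to $P_\pm$ both meet $V$.

Choose a class $h\in P_\pm$ which is ample at some very general point of $V\cap\Omega_\pm$. By Theorem \ref{thm:moduli}(iii), the members of $\MM_h$ with period in $\Omega_\pm$ form a connected manifold, whose periods are dense in one of the two conjugate components of $\Omega_\pm$. By Remark \ref{rmk:spread}, a variety with very general period in $\Omega_\pm$ contains a uniruled prime divisor with class in $\QQ d$.

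Since $\gamma P_-=P_+$, a variety with very general period in $\Omega_+$ also contains one with class in $\QQ\gamma d$. These two divisors have independent isotropic classes. The sum of the classes of their rulings is therefore positive, and it is good by Proposition \ref{prop:glue}(ii).
\end{proof}

We can now prove the main results.

\begin{proof}[Proof of Theorem \ref{thm:uniruled}]
Let $h$ be an ample class on $X$, and let $\beta$ be a good class, given by Proposition \ref{prop:start}. A positive definite subspace of $\Lambda_\QQ$ of dimension $3$ contains a nonzero class $h'$ orthogonal to both $\beta$ and $h$. Applying Proposition \ref{prop:orthogonal} twice, we find that $h'$ and then $h$ are good.

Choose a smooth curve mapping to $S_h$ through the point of $X$ and through a very general point. After a finite base change, its general fibres contain a family of prime divisors $D_s$ with rulings of class $kh$. By Lemma \ref{lem:class}, $[D_s]$ is a positive multiple of $h$. Let $D\subset X$ be the flat limit of the $D_s$. By the properness of the space of stable maps, every point of $D$ lies on a rational curve contained in $D$. Applying this to general points of the components of $D$, we see that they are all uniruled.
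\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:AJ}]
Combine Theorem \ref{thm:uniruled} with Proposition \ref{prop:AJ}.
\end{proof}

\section{Applications to the Kuga--Satake--Hodge conjecture}

The Lefschetz standard conjecture in degree $3$ for $X$ asserts that some algebraic cycle on $X\times X$ induces an isomorphism $H^{4n-3}(X)\to H^3(X)$.

\begin{corollary}\label{cor:standard}
Let $X$ be a hyper-K\"ahler variety with $b_2\geq5$ and $b_3\neq0$ which satisfies \textup{(U)}. Then $\Phi^2$ is surjective if and only if the Lefschetz standard conjecture in degree $3$ holds for $X$. In this case, Conjecture \ref{conj:KS} holds for $X$.
\end{corollary}

\begin{proof}
By Theorem \ref{thm:AJ}, there is an algebraic surjection from the first cohomology of a curve onto $H^{4n-3}(X)$. If the standard conjecture holds, we obtain by composition an algebraic surjection onto $H^3(X)$, and $\Phi^2$ is surjective.

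Conversely, suppose that $\Phi^2$ is surjective. Then we may take $N=H^3(X)$ in the proof of Proposition \ref{prop:criterion}. The class $z$, its transpose and a polarization of $A$ give an algebraic isomorphism $H^{4n-3}(X)\to H^3(X)$. The last assertion follows from Proposition \ref{prop:criterion} and Lemma \ref{lem:B}(iii).
\end{proof}

For Theorem \ref{thm:KS} we need Markman's monodromy reflection in all cohomological degrees. We recall its construction in order to record where it is supported.

\begin{proposition}[Markman]\label{prop:reflection}
Let $E$ be a prime exceptional divisor on a hyper-K\"ahler variety $X$. There is a monodromy operator $s_E$ of $H^\bullet(X)$ such that:
\begin{enumerate}[label=(\roman*)]
\item $s_E$ is an involution, it preserves the Hodge structure, and it acts on $H^2(X)$ as the reflection in $[E]$;
\item the image of $s_E-1$ restricts to zero on a nonempty Zariski open subset of $X$.
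\end{enumerate}
\end{proposition}

\begin{proof}
By \cite{Huy03}, a birational map between hyper-K\"ahler varieties induces a parallel transport isomorphism of their total Hodge structures. It is given by the graph plus cycles which dominate neither factor, so it is compatible with restriction to a small common open subset. We may thus replace $X$ by a birational model. By \cite[Proposition 1.4]{Dru11}, we can then assume that there is a projective birational contraction $X\to X'$ with exceptional locus $E$.

By \cite{Nam01}, the contraction extends to a morphism between the Kuranishi families over a finite map $\Def(X)\to\Def(X')$, and it is an isomorphism on general fibres. By \cite{Mar10} and \cite[\S3]{Mar13}, this finite map is the quotient by the involution $g$ which acts on periods by the reflection in $[E]$. For general $u\in\Def(X)$ we obtain an isomorphism $X_u\cong X_{g(u)}$. Parallel transport over $\Def(X)$ turns it into an operator $s_E$ on $H^\bullet(X)$, which is independent of $u$ and acts on $H^2(X)$ by that reflection. Exchanging $u$ and $g(u)$ shows that $s_E^2=1$. Letting $u$ tend to $0$ shows that $s_E$ preserves the Hodge structure.

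Let $K$ be a compact deformation retract of $X\setminus E$. Near $K$, the Kuranishi family of $X$ is the pull-back of that of $X'$, and the latter is smooth there. Hence $K$ embeds in $X_u$ and in $X_{g(u)}$ compatibly with parallel transport and with the above isomorphism. It follows that $s_E\alpha$ and $\alpha$ have the same restriction to $X\setminus E$, for every class $\alpha$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:KS}]
Let $E$ be a prime exceptional divisor, and write
\[
H^3(X)=F_E\oplus N_E
\]
for the decomposition into the eigenspaces of $s_E$ with eigenvalues $+1$ and $-1$. These are Hodge substructures, and $N_E\subset N^1H^3(X)$ by Proposition \ref{prop:reflection}(ii). The operator $s_E$ fixes $t$ and changes the sign of $[E]$. By the equivariance in Lemma \ref{lem:B}, it preserves $B_t$ and changes the sign of $B_{[E]}$. Thus $F_E$ and $N_E$ are orthogonal for $B_t$, and $F_E$ is isotropic for $B_{[E]}$.

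Both forms are nondegenerate by Lemma \ref{lem:B}(iii). Since $b_3\neq0$, it follows that $N_E\neq0$, and that $B_t$ is nondegenerate on $N_E\otimes\CC$. Proposition \ref{prop:criterion} now gives (i).

For (ii), the orthogonal complement of $\sum_EN_E$ for $B_t$ is the Hodge structure $F=\bigcap_EF_E$, where $E$ runs through all prime exceptional divisors. It is isotropic for every $B_{[E]}$. By Lemma \ref{lem:span}, it is then isotropic for $B_h$ with $h$ ample, and so $F=0$ by Lemma \ref{lem:B}(ii). Therefore $N^1H^3(X)=H^3(X)$, and $\Phi^2$ is surjective.
\end{proof}

\end{document}
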